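\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ddc}{\mathrm{dd}^{\mathrm c}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mor}{m}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Sym}{Sym}

\title{K\"ahler currents without the bounded mass property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be a real Bott--Chern $(1,1)$-class on an arbitrary compact complex manifold $X$. We prove that the volume of $\alpha$ is computed by the Morse integrals of the smooth forms representing $\alpha\boxplus\alpha$ on $X\times X$. This characterizes the Fujiki class with no assumption on Monge--Amp\`ere masses. It follows that the volume is upper semicontinuous under every smooth variation of the complex structure, and that Boucksom's conjecture holds, in all dimensions, for currents whose truncated masses grow sublinearly.
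\end{abstract}

\section{Introduction}

A line bundle on a compact complex manifold $X$ of dimension $n$ is big as soon as it has a semipositive curvature form which is positive at one point. This was conjectured by Grauert--Riemenschneider and proved by Siu \cite{Siu84} and Demailly \cite{Dem85}, who counted holomorphic sections. A class $\alpha\in H^{1,1}_{\mathrm{BC}}(X,\mathbb R)$ has no sections. It is called \emph{big} if it contains a K\"ahler current, that is, a closed current dominating a Hermitian form. By Demailly--P\u aun \cite[Theorem 3.4]{DP04}, big classes exist exactly when $X$ is \emph{Fujiki}, meaning bimeromorphic to a K\"ahler manifold. They conjectured that every nef class with $\alpha^n>0$ is big \cite[Conjecture 0.8]{DP04}. Boucksom \cite[\S4]{Bou02} conjectured the same for the class of a closed positive current $T$ whose absolutely continuous part satisfies $\int_XT_{\ac}^n>0$. For integral classes, see Popovici \cite{Pop08}, whose results are not used here.

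Both conjectures hold on K\"ahler manifolds \cite{DP04,Bou02}. Beyond that case, the transcendental methods depend on a uniform bound for the masses $\int_X(\omega+\ddc\varphi)^n$ of the potentials of a Hermitian form $\omega$. Chiose \cite{Chi16} proved the first conjecture when these masses are constant. Guedj--Lu \cite[Theorem C]{GL22} and Boucksom--Guedj--Lu \cite[Theorem C]{BGL} proved the two conjectures when they are bounded, which is the \emph{bounded mass property}. Xia--Zhang \cite{XZ26} have now shown that this property fails on a Hopf threefold. A criterion for bigness valid on all compact complex manifolds therefore requires a different argument.

For a real $(1,1)$-form $\eta$, let $\eta_+^n$ equal $\eta^n$ where $\eta\ge0$ and zero elsewhere. For a smooth closed form $\theta$ in the class $\alpha$, put
\[
\mor(\theta):=\inf_{u\in C^\infty(X,\mathbb R)}\int_X(\theta+\ddc u)_+^n,
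\qquad
\vol(\alpha):=\sup_T\int_XT_{\ac}^n .
\]
Here $T$ runs over the K\"ahler currents in $\alpha$, and $\vol(\alpha)=0$ if there are none. Demailly \cite{Dem10,Dem11} asked whether $\mor(\theta)=\vol(\alpha)$. We prove this formula for the form $\theta\boxplus\theta:=p_1^*\theta+p_2^*\theta$ on the square of any manifold.

\begin{theorem}\label{thm:main}
Let $X$ be a compact complex manifold of dimension $n$, and let $\theta$ be a smooth closed real $(1,1)$-form with class $\alpha$. Then
\[
\mor(\theta\boxplus\theta)=\binom{2n}{n}\vol(\alpha)^2 .
\]
In particular, $\alpha$ is big if and only if $\mor(\theta\boxplus\theta)>0$, and $X$ is Fujiki if and only if this holds for some $\theta$.
\end{theorem}

The left-hand side is an infimum of quantities which depend continuously on $\theta$ and on the complex structure. This has the following immediate consequence.

\begin{corollary}\label{cor:usc}
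Let $J_k\to J$ be a smoothly convergent sequence of complex structures on a compact manifold. Let $\theta_k\to\theta$ be a smoothly convergent sequence of closed real forms, with $\theta_k$ of type $(1,1)$ for $J_k$. Then
\[
\vol_J(\{\theta\})\ge\limsup_{k\to\infty}\vol_{J_k}(\{\theta_k\}).
\]
If the right-hand side is positive, then $J$ is Fujiki.
\end{corollary}

Semicontinuity was known for K\"ahler families \cite{Bou02}. Here nothing is assumed about the limit. For limits of K\"ahler manifolds with $c_1=0$, compare \cite{Li26}.

The second application replaces the bounded mass property by a growth condition on a single current.

\begin{theorem}\label{thm:current}
Let $T=\theta+\ddc\psi$ be a closed positive current on a compact complex manifold $X$, with $\int_XT_{\ac}^n>0$. Suppose that, for a Hermitian form $\omega>\pm\theta$,
\[
\liminf_{t\to\infty}\frac1t\int_X\bigl(\omega+\ddc\max(\psi,-t)\bigr)^n=0 .
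\]
Then the class of $T$ is big, and $X$ is Fujiki.
\end{theorem}

We do not prove Demailly's formula on $X$ itself, nor the two conjectures without a growth condition. Their hypotheses do pass to $X\times X$, so Theorem~\ref{thm:main} reduces them to integral inequalities. The Demailly--P\u aun conjecture follows if $\int\theta^n\le\int\theta_+^n$ for nef classes in every dimension. Boucksom's conjecture follows if $\int T_{\ac}^n\le\int\theta_+^n$ for positive currents $T\in\{\theta\}$ in every dimension.

\subsection*{Strategy of the proof}

Regularizing a quasi-psh function on small balls costs an amount of positivity governed by the negative part of the curvature of $T_X$ \cite{Kis79,Dem92}. If a \emph{closed} form bounds this negative part, the cost is only a change of class. That is harmless when one looks for a K\"ahler current in some class. Concentrating mass along the diagonal, an idea from \cite{DP04}, gives a singular metric on $T_X$ with such a bound (Proposition~\ref{prop:metric}). However, nothing is known about its singularities.

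The main point is that this metric can be used to regularize itself. Each round halves both the loss of positivity and the depth of the singularities, and adds logarithmic poles along a fixed analytic set. After finitely many rounds the loss is $O(\sqrt\eps)$ and, apart from these poles, the depth is $O(|\log\eps|)$.

Potentials of this depth have mass $O(|\log\eps|^n)$ (Lemma~\ref{lem:mass}). The reason is that hypersurfaces are Fujiki by induction on the dimension, and a neighborhood of a K\"ahler submanifold carries a closed form with positive $(1,1)$-part. Chiose's argument then gives a potential with curvature at least $c|\log\eps|^{-n}\omega$ wherever it is not too negative. Its suprema over the balls of the regularized metric are attained in that region. Since $\sqrt\eps\ll|\log\eps|^{-n}$, they define a K\"ahler current.

\paragraph*{Notation.}
Manifolds are connected, $\ddc=\mathrm i\partial\bar\partial$, and $\gamma_u=\gamma+\ddc u$. Norms, balls, eigenvalues and determinants refer to a fixed Hermitian form $\omega$. We use the Bedford--Taylor calculus and the Chern--Levine--Nirenberg (CLN) inequalities freely; see \cite{GZ17,BGL}. In particular, $(\gamma_u)_{\ac}^n\le\gamma_u^n$ for locally bounded $\gamma$-psh $u$. Constants $C$ may change from line to line and depend only on data that have been fixed. Until the proof of Theorem~\ref{thm:main}, we assume $n\ge2$.

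\section{Morse integrals and subsolutions}

\subsection{Subsolutions with prescribed volume form}

The first lemma uses Lamari's duality \cite{Lam99}, in the form with determinants given by Tosatti \cite[Proposition 2.3]{Tos26}.

\begin{lemma}\label{lem:sub}
Suppose $\mor(\theta)>0$, and let $\mu\ge0$ be an integrable volume form of mass at most $\mor(\theta)$. There is $\varphi\in\PSH(\theta)$ with $\sup\varphi=0$ such that
\begin{equation}\label{eq:sub}
\theta_\varphi\wedge G^{n-1}\ge\mu^{1/n}(G^n)^{1-1/n}
\qquad\text{for every Hermitian form }G.
\end{equation}
Every $\theta$-psh function satisfying \eqref{eq:sub} has the following properties.
\begin{enumerate}
\item[(1)] $(\theta_\varphi)_{\ac}^n\ge\mu$.
\item[(2)] If $u$ is smooth and $\mu$ is continuous near $x$, and $(\theta_u)_+^n<\mu$ at $x$, then $\varphi-u$ has no local maximum at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
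Every positive definite $(n-1,n-1)$-form can be written $S=G^{n-1}$. Let $Q(S)$ be the integral of the right-hand side of \eqref{eq:sub}. The integrand is the infimum of $\chi\wedge S$ over all $\chi\ge0$ with $\chi^n\ge\mu$. Hence $Q$ is concave and positively homogeneous.

If $\ddc S=0$, we can solve the linear equation $\theta_u\wedge S=cG^n$ with $c$ constant. The arithmetic-geometric mean inequality gives $c>0$ and $\mor(\theta)\le c^n\int G^n$. By H\"older's inequality, $\int\theta\wedge S\ge Q(S)$.

Thus the open convex cone $\{(S,r):S>0,\ r<Q(S)\}$ misses the subspace $\{(S,\int\theta\wedge S):\ddc S=0\}$. By Hahn--Banach, some functional $T(S)-c'r$ vanishes on the subspace and is positive on the cone. Clearly $c'\ge0$. Since Gauduchon metrics exist \cite{Gau77}, $c'\ne0$, and we may take $c'=1$. The current $T-\theta$ annihilates $\ker\ddc$, and $\ddc$ has closed range, so $T=\theta_\varphi$. Applying $T\ge Q$ to $fS$, for positive functions $f$, gives \eqref{eq:sub}.

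For (1), take absolutely continuous parts in \eqref{eq:sub} for a countable dense family of forms $G$. In (2), there is a form $G$ with constant coefficients such that $\theta_u\wedge G^{n-1}<\mu^{1/n}(G^n)^{1-1/n}$ near $x$. Then $\varphi-u$ is strictly subharmonic for $G$ near $x$.
\end{proof}

\begin{lemma}\label{lem:fujiki}
If $X$ is Fujiki, then $\mor(\theta)=\vol(\{\theta\})$.
\end{lemma}

\begin{proof}
On a K\"ahler manifold, every closed positive current $T$ cohomologous to a smooth form $\eta$ satisfies $\int T_{\ac}^n\le\int\eta_+^n$ \cite{Bou02,BD12,DT21}. Its class is big if $\int T_{\ac}^n>0$ \cite[Theorem 4.7]{Bou02}. Both facts pass to $X$ through a K\"ahler modification. The first gives $\vol\le\mor$. If $\mor(\theta)>0$, Lemma~\ref{lem:sub} gives a current $T$ with $\int T_{\ac}^n\ge\mor(\theta)$. The class is then big, and convex combinations of $T$ with a K\"ahler current give $\vol\ge\mor$.
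\end{proof}

\subsection{Blow-ups and hypersurfaces}

All blow-ups have smooth centers. For a smooth hypersurface $E=\{s=0\}$, choose a metric on $\mathcal O(E)$ and denote its curvature by $\kappa_E$. Thus $\ddc\log|s|^2=-\kappa_E$ off $E$.

\begin{lemma}\label{lem:restrict}
Suppose $\mor(\theta)>0$.
\begin{enumerate}
\item[(1)] If $\pi\colon X'\to X$ is a blow-up, then $\mor(\pi^*\theta)\ge\mor(\theta)$.
\item[(2)] If $E\subset X$ is a smooth hypersurface, then $\mor\bigl((\theta-\nu\kappa_E)|_E\bigr)>0$ for some $\nu>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise there are a smooth function $u$ and a smooth volume form $\mu'>(\pi^*\theta+\ddc u)_+^n$ of mass $\mor(\theta)$. Apply Lemma~\ref{lem:sub} to $\pi_*\mu'$. The function $\pi^*\varphi$ satisfies \eqref{eq:sub} for $\mu'$ off the exceptional divisor, hence everywhere. Part (2) of that lemma fails at a maximum point of $\pi^*\varphi-u$.

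(2) Suppose not, and fix $\delta>0$. For large $\nu_0$, the form $\theta-\nu_0\kappa_E$ has negative degree for a Gauduchon metric. So there is a smooth $u_*$ such that $\theta-\nu_0\kappa_E+\ddc u_*$ has negative trace everywhere. There is a smooth family $U_\nu\in C^\infty(X)$, $0\le\nu\le\nu_0$, with $U_{\nu_0}=u_*$ and
\[
\int_0^{\nu_0}\int_E(\eta_\nu)_+^{n-1}\,\mathrm d\nu<\delta,
\qquad \eta_\nu:=(\theta-\nu\kappa_E+\ddc U_\nu)|_E .
\]
Indeed, by compactness we can first find a piecewise constant family. We then join its finitely many values by convex combinations over very short intervals.

Let $\chi$ be smooth and convex, with $\chi'=0$ on $(-\infty,-2]$ and $\chi'=\nu_0$ on $[-1,\infty)$. For large $A$, set
\[
\tau=A^{-1}\log|s|^2,\qquad u=A\chi(\tau)+U_{\chi'(\tau)}.
\]
This function is smooth on $X$. On $\{\tau\ge-1\}$ we have $(\theta_u)_+^n=0$. On $\{\tau\le-2\}$ the form $\theta_u$ is independent of $A$, and the volume of this set tends to zero. On the remaining shell, use coordinates $(z,w)$ with $E=\{w=0\}$, and the coframe formed by the $\mathrm dz_j$ and $\zeta=A^{-1/2}\mathrm dw/w$. In this coframe $\mathrm dw=o(1)$ and $\sqrt A\,\partial\tau=\zeta+o(1)$, so
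\[
\theta_u=\eta_{\chi'(\tau)}+\chi''(\tau)\,\mathrm i\zeta\wedge\bar\zeta+o(1)
\]
uniformly as $A\to\infty$. Integration over $\arg w$ turns $\mathrm i\zeta\wedge\bar\zeta$ into $2\pi\,\mathrm d\tau$ in the limit. Hence $\mor(\theta)\le2\pi n\delta$, which is false for small $\delta$.
\end{proof}

The proof of Theorem~\ref{thm:main} is an induction on the following hypothesis.
\begin{itemize}
\item[(H)] There are smooth closed real $(1,1)$-forms $\theta_1,\theta_2$ on $X$ with $\mor(\theta_1\boxplus\theta_2)>0$.
\end{itemize}
Applying Lemma~\ref{lem:restrict} to one factor at a time shows that (H) passes to blow-ups and to smooth hypersurfaces. Testing with functions $u_1\boxplus u_2$ gives
\begin{equation}\label{eq:product}
\mor(\theta_1\boxplus\theta_2)\le\binom{2n}{n}\mor(\theta_1)\mor(\theta_2).
\end{equation}

\section{A singular metric on the tangent bundle}

\subsection{Weights and ellipsoids}

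Let $p\colon W\to X$ be a holomorphic vector bundle and $\gamma$ a smooth real $(1,1)$-form on $X$. A \emph{$\gamma$-psh weight} is a $p^*\gamma$-psh function $\Psi$ on $W$ with $\Psi(cw)=\Psi(w)+\log|c|^2$. It is \emph{Hermitian} if $H=\e^\Psi$ is a semipositive Hermitian form on each fiber. When $\gamma=0$, local convolutions of $H$ are Griffiths seminegative and decrease to $H$. It follows that exterior powers of Hermitian weights are again psh weights. In particular, for $W=T_X^*$, the function $\log\det H$ is $(n\gamma+\kappa)$-psh or identically $-\infty$. Here $\kappa$ is the curvature of $\det T_X$.

A semipositive Hermitian form $H$ on the dual of a vector space defines the \emph{ellipsoid}
\[
K(H):=\{v:|\xi(v)|^2\le H(\xi)\text{ for all }\xi\}.
\]
Its semi-axes are the square roots of the eigenvalues of $H$.

\begin{lemma}\label{lem:sup}
Let $H_z$ be semipositive Hermitian forms on $(\mathbb C^n)^*$ such that $H_z(\xi)$ is psh in $(z,\xi)$. If $f$ is psh near $\{(z,v):v\in K(H_z)\}$, then
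\[
F(z):=\sup_{v\in K(H_z)}f(z,v)
\]
is psh. If $H$ and $f$ are continuous and $H$ is positive definite, it suffices that $f$ be psh near the points where the supremum is attained.
\end{lemma}

\begin{proof}
Convolving in $z$ and adding $j^{-1}\e^{|z|^2}|\xi|^2$, we obtain smooth, strictly Griffiths negative metrics decreasing to $H$. The corresponding suprema decrease to $F$. In the continuous case, their maximum points accumulate only at maximum points for $H$. We may therefore assume that $K(H_z)$ is the unit ball of a smooth, strictly Griffiths positive metric. Let the supremum at $z_0$ be attained at $v_0$. In a normal frame at $z_0$, the constant extension $v(z)$ of $v_0$ satisfies $|v(z)|\le|v_0|$ near $z_0$. Thus $F(z)\ge f(z,v(z))$, with equality at $z_0$. Since $F$ is upper semicontinuous, it is psh.
\end{proof}

We also need the positivity of direct images \cite{Ber09,PT18}, \cite[Theorem 21.1]{HPS18}. Applied to $\mathcal O(m+n)$ on the bundle of lines in $W$, it reads as follows. Suppose $W$ has rank $n$, fix a smooth metric on it, and let $\Psi$ be a $\gamma$-psh weight. For a homogeneous polynomial $P$ of degree $m$ on $W_x$, put
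\[
\|P\|_x^2:=\int_{|w|=1}|P(w)|^2\e^{-(m+n)\Psi(w)} .
\]
There is a coherent subsheaf $\mathcal F_m\subset\Sym^mW^*$ whose fiber at almost every $x$ is $\{P:\|P\|_x<\infty\}$. Where $\mathcal F_m$ is locally free, the logarithm of the squared dual norm agrees almost everywhere with a Hermitian $((m+n)\gamma+\kappa')$-psh weight on $\mathcal F_m^*$, where $\kappa'$ is the curvature of $\det W^*$. The form $\gamma$ need not be closed, since locally it can be approximated by closed forms.

Take $W=T_X^*$ and $m=1$, and suppose $\Psi$ is bounded on the unit sphere of almost every fiber. We obtain a Hermitian $((n+1)\gamma+\kappa)$-psh weight $\log H[\Psi]$ on $T_X^*$, positive definite almost everywhere. The map $\Psi\mapsto H[\Psi]$ is increasing, and
\begin{equation}\label{eq:herm}
H[\Psi+f]=\e^{(n+1)f}H[\Psi]\qquad\text{for functions $f$ on $X$}.
\end{equation}

\subsection{The metric given by the diagonal}

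\begin{proposition}\label{prop:metric}
If $X$ satisfies {\rm(H)}, there are a smooth closed form $\beta$, a function $b_0\in\PSH(\beta)$, and a Hermitian $\beta$-psh weight $\log H_0$ on $T_X^*$ with $\det H_0\not\equiv0$.
\end{proposition}

\begin{proof}
Blow up the diagonal of $X\times X$. The exceptional divisor is the bundle of lines in $T_X$, with normal bundle $\mathcal O(-1)$. Lemmas~\ref{lem:restrict} and~\ref{lem:sub} give a $\gamma_0$-psh weight $\Psi_0$ on $T_X$, where $\gamma_0=(\theta_1+\theta_2)/\nu$. The corresponding current on the exceptional divisor has positive definite absolutely continuous part. By Fubini's theorem, its restriction to almost every fiber $\mathbb P^{n-1}$ has positive non-pluripolar mass.

Let $\mathcal F_m\subset\Sym^mT_X^*$ be the sheaves attached to $\Psi_0$, and define the coherent sheaves
\[
\mathcal G_m:=\{Q\in\Sym^{m-1}T_X^*:Q\cdot T_X^*\subset\mathcal F_m\}.
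\]
We claim that $\mathcal G_m\ne0$ for some $m$. On a K\"ahler manifold, a potential of positive non-pluripolar mass dominates the potential of a K\"ahler current \cite[Proposition 3.6]{DX24}. So, for almost every $x$, we have $\Psi_0\ge(1-\delta)\Psi'+\delta\log|v|^2$ on $T_{X,x}$, with $\delta>0$ and $\Psi'$ a psh weight. For large $m$, Nadel's vanishing theorem on $\mathbb P^{n-1}$ gives a nonzero polynomial $Q$ of degree $m-1$ with $\int_{|v|=1}|Q|^2\e^{-(m+n)\Psi_0}<\infty$. Choosing $x$ outside the countably many exceptional null sets proves the claim.

Write $\mathcal F=\mathcal F_m$ and $\mathcal G=\mathcal G_m$, of ranks $r$ and $s$. They are torsion-free, hence locally free off an analytic set of codimension at least two. There, multiplication by $\xi\in T_X^*$ maps $\mathcal G$ to $\mathcal F$ and gives
\[
\textstyle\bigwedge^s\xi\in(\det\mathcal G)^{-1}\otimes\bigwedge^s\mathcal F
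=(\det\mathcal G)^{-1}\otimes\det\mathcal F\otimes\bigwedge^{r-s}\mathcal F^* .
\]
This is holomorphic and homogeneous of degree $s$ in $\xi$. Over a general point of $X$ it vanishes only for $\xi=0$. Put smooth metrics on the two determinant line bundles, and the dual $L^2$ metric on $\mathcal F^*$. Then $\Psi_1:=s^{-1}\log|\bigwedge^s\xi|^2$ is a psh weight on $T_X^*$ for some smooth closed form. It extends across the set of codimension two, and it is bounded on almost every unit sphere. Hence $H:=H[\Psi_1]$ is positive definite almost everywhere, and $\log H$ is $\beta'$-psh for a smooth closed form $\beta'$.

Put $\beta=\beta'+\gamma_0$ and $b_0(x)=\sup_{K(H_x)}\Psi_0$. Lemma~\ref{lem:sup}, applied after twisting by local potentials, shows that $b_0\in\PSH(\beta)$. By \eqref{eq:product} and Lemma~\ref{lem:sub}, there is $\varphi\in\PSH(\gamma_0)$. Take $H_0=\e^\varphi H$.
\end{proof}

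\section{Potentials with logarithmic poles}

\subsection{The mass bound}

Call a quasi-psh function $\rho\le0$ \emph{logarithmic} if $\e^\rho$ is smooth and locally comparable to $\sum|g_j|^2$, where the $g_j$ generate a nonzero coherent ideal sheaf on $X$. Every such ideal has a logarithmic function, constructed as in \cite[Lemma 2.1]{DP04}. Sums of logarithmic functions are logarithmic. We write $\rho_Y$ for one attached to a submanifold $Y$.

The inductive hypothesis will enter through the following condition.
\begin{itemize}
\item[(F)] Every smooth hypersurface in an iterated blow-up of $X$ is Fujiki.
\end{itemize}

\begin{lemma}\label{lem:mass}
Assume {\rm(F)}. Let $\rho$ be logarithmic, with polar set $Z$, and let $A\ge1$. There is $C$ such that, for all $L\ge1$ and all $u\in\PSH(A\omega)$ with $A\rho-L\le u\le0$,
\[
\int_{X\setminus Z}(A\omega+\ddc u)^n\le CL^n .
\]
\end{lemma}

\begin{proof}
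Call a logarithmic function on any compact manifold \emph{good} if the conclusion holds for all $A$. By \cite{BK07}, it suffices to test smooth $u$. If $\rho$ is good, then truncation shows that every smooth $A\omega$-psh function $u\le0$ has mass at most $CL^n$ on $\{u>A\rho-L\}$. This gives the following rule.
\begin{itemize}
\item[$(*)$] Let $\pi\colon X'\to X$ be an iterated blow-up or the identity. If $\pi^*\rho\ge\pi^*\rho_1+\rho_2-C$, with $\rho_1$ good on $X$ and $\rho_2$ good on $X'$, then $\rho$ is good.
\end{itemize}
Indeed, if $u\ge A\rho-L$, then at each point $\pi^*u$ exceeds $2A\pi^*\rho_1-L-C'$ or $2A\rho_2-L-C'$. Moreover $\pi^*\omega$ is dominated by a Hermitian form on $X'$. Note that $\rho=0$ is good by CLN.

We first show that $\rho_Y$ is good when $Y$ is K\"ahler. Pull back a K\"ahler form by a smooth retraction onto $Y$, add a large multiple of $\ddc\operatorname{dist}(\cdot,Y)^2$, and rescale. This gives a closed real $2$-form $\Omega$ near $Y$ with $\Omega^{1,1}\ge A\omega$. The forms $(\Omega^{2,0}\wedge\Omega^{0,2})^k$ are positive, so near $Y$
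\[
(A\omega+\ddc u)^n\le(\Omega^{1,1}+\ddc u)^n\le(\Omega+\ddc u)^n .
\]
Let $\chi$ be a cutoff supported in this neighborhood and equal to $1$ near $Y$. For $k\ge1$,
\[
\int\chi\,\Omega^{n-k}\wedge(\ddc u)^k=\int u\,\ddc(\chi\Omega^{n-k})\wedge(\ddc u)^{k-1}.
\]
Since $\mathrm d\Omega=0$, the last integrand is supported in $\operatorname{supp}\mathrm d\chi$. Away from $Y$ we have $|u|\le L+C$. Thus CLN bounds these integrals, and the mass on $\{\chi<1\}$, by $CL^n$.

Next we show, by induction on $\dim Y$, that $\rho_Y$ is good when $Y$ is Fujiki. Finitely many blow-ups make $Y$ K\"ahler \cite[proof of Theorem 3.4]{DP04}. Blow up the ambient manifold along the same centers $B_j\subset Y_j$, where $Y_0=Y$ and $Y_{j+1}$ is the strict transform of $Y_j$. At each stage
\[
\pi^*\rho_{Y_j}=\pi^*\rho_{B_j}+\rho_{Y_{j+1}}+O(1).
\]
The centers have smaller dimension, and they are Fujiki because they are submanifolds of Fujiki manifolds \cite{Fuj78,Var89}. So the claim follows from $(*)$.

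Finally, by Hironaka's principalization theorem, $\pi^*\rho=\sum a_j\rho_{E_j}+O(1)$ on some iterated blow-up, with smooth hypersurfaces $E_j$ and $a_j\in\mathbb N$. Apply (F) and $(*)$.
\end{proof}

\subsection{Two subsolutions}

In this subsection we assume (F) and $\mor(\theta)>0$. Let $V$ be the largest nonpositive $\theta$-psh function.

\begin{lemma}\label{lem:pole}
For every logarithmic $\rho$ there are $\delta>0$ and $V'\in\PSH(\theta)$ such that
\[
V'\le V,\qquad V'\le\max(V,\rho)+\delta\rho .
\]
\end{lemma}

\begin{proof}
Let $Z$ be the polar set of $\rho$, and put $u=\max(V,\rho)$. Rescale $\omega$ so that $\theta\le\omega$ and $\rho$ is $\omega$-psh. Take smooth $\omega$-psh functions $u_k\downarrow u$ and $0\ge\rho_j\downarrow\rho$. Put
\[
\chi_{k,j}:=3\omega+\ddc u_k+\delta(\omega+\ddc\rho_j),
\]
and define $\chi_{\infty,j}$ in the same way using $u$. By Lemma~\ref{lem:mass}, $Z$ has a compact neighborhood $D$ with $\int_{D\setminus Z}(3\omega+\ddc u)^n<\mor(\theta)/2$. The same lemma, applied to $u+\rho_j$, shows that the other terms of $\chi_{\infty,j}^n$ have mass at most $C\delta$ on $X\setminus Z$. Fix $\delta$ so that $\int_{D\setminus Z}\chi_{\infty,j}^n<\mor(\theta)$ for all $j$.

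Fix $j$ and $0<\eta<1$, and put $w=u_k-\eta\rho+\delta\rho_j$. Then $\theta_w\le\chi_{k,j}$ off $Z$. Every nonpositive $\theta$-psh function $\varphi$ satisfies $\varphi\le u_k$, so
\[
\varphi-w\le\eta\rho-\delta\rho_j .
\]
The right-hand side is negative on an open neighborhood $O$ of $Z$ independent of $k$. Outside $D$, it is bounded by a constant $C_D\ge0$ independent of $j$, $k$ and $\eta$.

For large $k$ we have $\int_{D\setminus O}\chi_{k,j}^n<\mor(\theta)$. Choose a smooth volume form $\mu$ of mass $\mor(\theta)$ with $\mu>\chi_{k,j}^n$ on $D\setminus O$, and take $\varphi$ from Lemma~\ref{lem:sub}. The maximum of $\varphi-w$ is not attained in $D\setminus O$, so $\varphi\le w+C_D$. Now let $k\to\infty$, $\eta\to0$ and $j\to\infty$, using the compactness of normalized $\theta$-psh functions. Subtracting $C_D$ from the limit gives $V'$.
\end{proof}

Fix a compact convex set $\mathcal K$ of nonpositive $\theta$-psh functions which contains all those with supremum zero. The next lemma localizes the argument of Chiose \cite{Chi16}, in the form given by Popovici \cite{Pop16}.

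\begin{lemma}\label{lem:strict}
For every logarithmic $\rho$ there is $c>0$ such that, for each $L\ge1$, some $\psi\in\mathcal K$ satisfies
\[
\theta_\psi\ge\frac{c}{L^n}\Bigl(1+\frac{\psi}{L-\rho}\Bigr)\omega .
\]
\end{lemma}

\begin{proof}
The function $1/(L-\rho)$ is continuous. As $\psi$ runs over $\mathcal K$, the differences of the two sides therefore form a compact convex set of currents. By Hahn--Banach, it suffices to satisfy the inequality integrated against one positive definite $(n-1,n-1)$-form $S$ at a time. Normalize $\mu=\omega\wedge S$ to have mass one. By Lemma~\ref{lem:sub}, there is $\psi\in\mathcal K$ such that $T=(\theta_\psi)_{\ac}$ satisfies $T^n\ge\mor(\theta)\mu$.

Let $B=\{\psi>2\rho-2L\}$. If $\mu(B)\le1/2$, the integral of the right-hand side is nonpositive and we are done. Suppose $\mu(B)>1/2$. Lemma~\ref{lem:mass}, applied to $\max(\psi,2\rho-2L)$, gives $\int_BT^{n-1}\wedge\omega\le CL^n$. If $\lambda_1$ is the smallest eigenvalue of $T$, then $T\wedge S\ge\lambda_1\mu$ and $nT^{n-1}\wedge\omega\ge\mor(\theta)\lambda_1^{-1}\mu$. By Cauchy--Schwarz,
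\[
nCL^n\int_X\theta_\psi\wedge S\ge\mor(\theta)\int_B\lambda_1\,\mu\int_B\lambda_1^{-1}\mu\ge\frac{\mor(\theta)}4 .
\]
Since $\psi\le0$, we can take $c=\mor(\theta)/(4nC)$.
\end{proof}

\subsection{Suprema over small ellipsoids}

\begin{lemma}\label{lem:lower}
For every quasi-psh function $f$ and every $\lambda>0$, there is a logarithmic $\rho$ such that
\[
\sup_{B(x,r)}f\ge\lambda\log r^2+\rho(x),\qquad x\in X,\quad0<r\le1 .
\]
If $\lambda$ is large enough, one constant function $\rho$ works for all $f\in\mathcal K$.
\end{lemma}

\begin{proof}
Take $m\ge\max(1,n/\lambda)$. The germs $g$ for which $|g|^2\e^{-mf}$ is integrable form a nonzero coherent ideal. For local generators and small $r$, the mean value inequality gives $|g(x)|^2\le Cr^{-2n}\exp(m\sup_{B(x,r)}f)$. This proves the first assertion. For the second, take $g=1$ and $m$ small, and use Skoda's uniform integrability theorem.
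\end{proof}

Cover $X$ by finitely many coordinate balls $U_i\Subset U_i'$, with $\omega\le\ddc|z|^2\le2\omega$ on $U_i'$. Suppose that $\gamma$ is closed and $f$ is $(\gamma+\tau\omega)$-psh, with $0\le\tau\le1$. Let $q_i$ be the sum of $\tau|z|^2$ and a fixed potential of $\gamma$ on $U_i'$, so that $f+q_i$ is psh. For $x\in U_i$ and a small ellipsoid $K\subset T_{X,x}=\mathbb C^n$, put
\[
S_i(f,K):=\sup_{v\in K}(f+q_i)(x+v)-q_i(x).
\]

Call $K$ \emph{$\eps$-admissible} if its smallest and largest semi-axes satisfy $0<\sigma_+^2\le\eps\sigma_-$. Then $\sigma_+\le\eps$. A change of coordinates differs from its linear part by $O(\sigma_+^2)$ on $K$, and vectors of that length lie in $C\eps K$. So, for small $\eps$,
\begin{equation}\label{eq:charts}
S_i(f,\e^{-C\eps}K)\le S_j(f,K)+C\eps,
\qquad
S_i(f,K)\ge\sup_{B(x,\sigma_-/C)}f-C\eps .
\end{equation}
These inequalities use only that the $q_i$ are uniformly Lipschitz.

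We glue as in \cite{Dem92}. Let $f_i$ be $\gamma'$-psh on $U_i$, with $f_i\le f_j+\eta$ on overlaps. Choose cutoffs $0\le\chi_i\le1$, compactly supported in $U_i$, such that the sets $\{\chi_i=1\}$ cover $X$. Then $\max_i(f_i+2\eta\chi_i)$ is $(\gamma'+C\eta\omega)$-psh and lies between $f_i$ and $f_i+3\eta$ on $U_i$. This construction preserves continuity and applies equally to weights.

\section{Proof of the main theorem}

\begin{proposition}\label{prop:main}
If $n\ge2$ and $X$ satisfies {\rm(H)} and {\rm(F)}, then $X$ carries a K\"ahler current.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:main}]
We show by induction on $n$ that (H) implies that $X$ is Fujiki. Curves are K\"ahler. If $n\ge2$, every smooth hypersurface in an iterated blow-up of $X$ satisfies (H), so (F) holds. The proposition and \cite[Theorem 3.4]{DP04} complete the induction.

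If either side of the formula in the theorem is positive, $X$ is therefore Fujiki. Lemma~\ref{lem:fujiki}, which is elementary for curves, and \eqref{eq:product} give
\[
\binom{2n}n\vol(\alpha)^2\le\vol(\alpha\boxplus\alpha)=\mor(\theta\boxplus\theta)\le\binom{2n}n\vol(\alpha)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $\theta=\theta_1$, so that $\mor(\theta)>0$. Take $\beta$, $b_0$ and $H_0$ from Proposition~\ref{prop:metric}, normalized by $b_0\le0$ and $H_0\le|\cdot|^2$. Replacing them by $\beta+\theta$, $b_0+V$ and $\e^VH_0$, we may assume $b_0\le V$. Set
\[
\Psi:=\log H_0,\qquad \ell:=b_0+\log\det H_0,\qquad\gamma_1:=(n+1)\beta+\kappa .
\]
Then $\ell$ is $\gamma_1$-psh, $\ell\le V$, and $\Psi\ge\ell+\log|\xi|^2$. The eigenvalues of $\e^{-b_0}H_0$ lie in $[\e^\ell,\e^{-\ell}]$. By Lemmas~\ref{lem:lower} and~\ref{lem:pole}, there are a logarithmic $\rho_0$, a number $A>0$ and a $\theta$-psh function $V'\le V$ with
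\begin{gather}
\sup_{B(x,r)}\ell\ge\tfrac1{12}\log r^2+\rho_0(x),\label{eq:rho0}\\
A(V-V')\ge-11\rho_0\quad\text{on }\{V>11\rho_0\}.\label{eq:gap}
\end{gather}
The function $g:=b_0+6\ell+AV'$ is $\gamma_2$-psh, where $\gamma_2:=\beta+6\gamma_1+A\theta$. Put
\[
N:=n+2,\qquad\lambda:=\frac1{2(n+1+N)},\qquad\gamma:=2(\gamma_1+N\gamma_2).
\]
Choose a logarithmic $\rho\le\rho_0$, with polar set $Z$, such that
\begin{equation}\label{eq:rho}
\sup_{B(x,r)}g\ge\tfrac\lambda2\log r^2+\rho(x).
\end{equation}
These data are now fixed. Let $\eps>0$ be small and put $L=\log(1/\eps)$. The constants below depend neither on $\eps$ nor on the gauge introduced in Step~2.

\medskip
\emph{Step 1.} We construct a potential much less singular than $g$. More precisely, we find a $(\gamma_2+C\eps\omega)$-psh function $h\le0$ such that
\begin{equation}\label{eq:pair}
g_\eps:=g-L-C\le h+\ell+\rho_0 .
\end{equation}

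Let $k$ be a potential of $\gamma_2$ on $U_i$. For $w\in\mathbb C^*$, consider the form
\[
|w|^2\e^{k+6\ell+AV'}H_0=\e^{t-b_0}H_0,\qquad t:=\log|w|^2+k+g .
\]
The left-hand side is psh in $(x,w,\xi)$. Let $K(x,w)$ be its ellipsoid. Let $D_i\subset U_i\times\mathbb C^*$ be the pseudoconvex domain on which its Euclidean trace is less than a small fixed constant. By Lemma~\ref{lem:sup}, $\Phi_i:=S_i(\ell,K(x,w))$ is $\gamma_1$-psh on $D_i$. For a constant $C_0$ to be chosen, set
\[
h_i(x):=\inf_{w}\max\bigl\{-\log|w|^2-k-3L-C_0,\ \ b_0+AV+6\Phi_i\bigr\}.
\]
Both entries are $\gamma_2$-psh and depend on $w$ only through $|w|$. By Kiselman's minimum principle \cite{Kis78}, $h_i$ is $\gamma_2$-psh or identically $-\infty$.

Fix $x$ at which $g$ and $\rho_0$ are finite, and put $t_*=3(\ell+\rho_0)-2L$. The logarithms of the eigenvalues of $\e^{t-b_0}H_0$ lie in $[t+\ell,t-\ell]$, so $K(x,w)$ is $\eps$-admissible for $t\le t_*$. The first entry equals $g-t-3L-C_0$ and decreases in $t$, while the second is nondecreasing. At $t=t_*$, \eqref{eq:charts} and \eqref{eq:rho0} give $6\Phi_i\ge\frac12(t_*+\ell)+6\rho_0-C$. There, the second entry minus the first is
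\[
t_*+A(V-V')+6(\Phi_i-\ell)+3L+C_0
\ge-\ell+\tfrac{21}2\rho_0+A(V-V')+C_0-C .
\]
For $C_0\ge C$ this is nonnegative. That is clear if $\ell\le11\rho_0$; otherwise $V\ge\ell>11\rho_0$ and \eqref{eq:gap} applies.

The infimum may therefore be restricted to $t\le t_*$. Consequently
\[
g-t_*-3L-C_0\le h_i\le C\eps,
\]
and \eqref{eq:charts} gives $h_i\le h_j+C\eps$ on overlaps. Inequalities between quasi-psh functions which hold almost everywhere hold everywhere. Gluing the $h_i$ and subtracting a constant gives $h\le0$ with $g-L-C\le h+3(\ell+\rho_0)$. This proves \eqref{eq:pair}.

\medskip
\emph{Step 2.} We define a regularization operator. A \emph{gauge with loss $\tau$} is a pair $(H,b)$ with the following properties.
\begin{enumerate}
\item[(1)] $\log H$ is a Hermitian weight on $T_X^*$, $b\le0$ is a function, and both are $(\gamma+\tau\omega)$-psh.
\item[(2)] Off $Z$, both are finite and continuous, and $H$ is positive definite.
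\item[(3)] The logarithms $a_-\le a_+$ of the extreme eigenvalues of $\e^{-b}H$ satisfy
\begin{equation}\label{eq:gauge}
2a_+\le a_-,\qquad a_+\le2\rho_0 .
\end{equation}
\end{enumerate}
Its \emph{depth} is $d:=-a_--b$, so that $\e^{-d}$ is the smallest eigenvalue of $H$. We work off $Z$. The quasi-psh functions that we construct are locally bounded above, so they extend across $Z$.

Given a gauge and $t\le0$, the ellipsoid $K_t:=K(\eps^2\e^{t-b}H)$ is $\eps$-admissible. For $f\in\{\ell,g_\eps,h,\Psi\}$, put
\[
\cR_if:=\inf_{t\le0}\bigl(S_i(f,K_t)-\lambda t\bigr).
\]
When $f=\Psi$, the covector $\xi$ is a parameter, held constant in the coordinates of $U_i'$.

Near a given point, choose $k$ with $\gamma+\tau\omega\le\ddc k\le\gamma+(\tau+\eps)\omega$, and substitute $t=\log|w|^2+k+b$. Then $K_t=K(\eps^2|w|^2\e^kH)$, the domain $\{t<0\}$ is pseudoconvex, and
\begin{equation}\label{eq:legendre}
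\cR_if+\lambda b+q_i+\lambda k=\inf_w\Bigl(\sup_{x+K_t}(f+q_i)-\lambda\log|w|^2\Bigr).
\end{equation}
This is psh by Lemma~\ref{lem:sup} and the minimum principle.

The functions $\ell$, $h$ and $\Psi-\log|\xi|^2$ all dominate $g_\eps$. By \eqref{eq:charts} and \eqref{eq:rho},
\begin{equation}\label{eq:coercive}
S_i(g_\eps,K_t)-\lambda t\ge\tfrac\lambda2(a_--t)+\rho-CL .
\end{equation}
So, locally off $Z$, each infimum is attained in a fixed compact interval. The supremum of a psh function over $x+\e^sK$ is convex in $s$, and therefore varies continuously with $x$ and with the nondegenerate ellipsoid $K$. Hence $\cR_if$ is continuous off $Z$.

For scalar $f$, \eqref{eq:charts} gives $\cR_if\le\cR_jf+C\eps$. For $f=\Psi$, a change of chart also moves $\xi$ by at most $C\eps\e^{(t+a_+)/2}|\xi|$. Since $H_0\le|\cdot|^2$, this changes the norm $\exp\frac12S_i(\Psi,K_t)$ by at most the same amount, up to a constant. By \eqref{eq:rho0}, the square of that norm is at least
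\[
C^{-1}|\xi|^2\exp\bigl(\tfrac1{12}(t+a_--2L)+\rho_0\bigr).
\]
Conditions \eqref{eq:gauge} give $a_+-\frac1{12}a_--\rho_0\le0$, so the relative error is at most $C\sqrt\eps$.

We can thus glue the $\cR_if$ to a function $\cR f$. After subtracting a bounded constant, $\cR f\le0$ for scalar $f$, and $\cR\Psi\le\log|\xi|^2$. The function $\cR f+\lambda b$ is psh with respect to
\begin{equation}\label{eq:twist}
\gamma_f+\lambda(\gamma+\tau\omega)+C\sqrt\eps\,\omega,
\end{equation}
where $\gamma_f=\gamma_1,\gamma_2,\gamma_2,\beta$ for $f=\ell,g_\eps,h,\Psi$ respectively. Moreover
\begin{gather}
\cR\Psi\ge\cR\ell+\log|\xi|^2-C,\label{eq:R1}\\
\lambda a_-+\rho-CL\le\cR g_\eps\le\cR h+\cR\ell+\rho_0+C.\label{eq:R2}
\end{gather}
Inequality \eqref{eq:R1} follows by monotonicity, and the lower bound in \eqref{eq:R2} follows from \eqref{eq:coercive}. For the upper bound, note that $K_t$ has radius at most $\e^{\rho_0(x)}$ and that $\e^{\rho_0}$ is Lipschitz. Hence $\rho_0\le\rho_0(x)+C$ on $x+K_t$. Now take the supremum of \eqref{eq:pair} over $x+K_{t_1+t_2}$, where $t_1$ and $t_2$ realize the infima for $h$ and $\ell$.

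\medskip
\emph{Step 3.} We improve the gauge. Define
\[
H':=\e^{-C_1}\exp\bigl(N\cR g_\eps+\tfrac12b\bigr)H[\cR\Psi],
\qquad
b':=\cR\ell+N\cR h+\tfrac12b,
\]
where $C_1$ is a large constant. Recall that $(n+1+N)\lambda=\frac12$. By \eqref{eq:herm} and \eqref{eq:twist}, both $\log H'$ and $b'$ are psh with respect to
\[
\gamma_1+N\gamma_2+\tfrac12(\gamma+\tau\omega)+C\sqrt\eps\,\omega
=\gamma+\bigl(\tfrac12\tau+C\sqrt\eps\bigr)\omega .
\]
Put $a=-\cR\ell\ge0$ and $\Gamma=\cR h-\cR g_\eps$. By \eqref{eq:R2}, $\Gamma\ge a-\rho_0-C$. By \eqref{eq:herm} and \eqref{eq:R1}, the logarithms of the eigenvalues of $H[\cR\Psi]$ lie in $[-(n+1)a-C,C]$. Therefore
\[
-na-N\Gamma-C_1-C\le a'_-\le a'_+\le a-N\Gamma-C_1+C .
\]
Since $N=n+2$, conditions \eqref{eq:gauge} hold for $(H',b')$ once $C_1$ is large. So $(H',b')$ is a gauge. Its depth satisfies
\[
d'\le-(n+1)\cR\ell-N\cR g_\eps-\tfrac12b+C\le\tfrac12d+C(L-\rho),
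\]
where we used \eqref{eq:R2} to bound both $\cR\ell$ and $\cR g_\eps$ from below.

Start from $H=\e^{2\rho_0}|\cdot|^2$ and $b=0$. This is a gauge with bounded loss and depth $-2\rho_0$. After finitely many improvements, we obtain a gauge with
\begin{equation}\label{eq:tame}
\tau\le C\sqrt\eps,\qquad -a_-\le d\le C(L-\rho).
\end{equation}

\medskip
\emph{Step 4.} We use this gauge to construct the K\"ahler current. For $y\in x+K_0$, we have $\e^{\rho(y)}\le\e^{\rho(x)}+C\e^{a_-(x)/4}$, because $\e^\rho$ is Lipschitz and $2a_+\le a_-$. Together with \eqref{eq:tame}, this gives
\begin{equation}\label{eq:xy}
-a_-(x)\le C\bigl(L-\rho(y)\bigr).
\end{equation}
By Lemma~\ref{lem:lower}, there is $\Lambda\ge1$ such that every $\psi\in\mathcal K$ satisfies
\begin{equation}\label{eq:skoda}
\sup_{x+K_t}\psi\ge\Lambda(t+a_--2L)-C .
\end{equation}
Put $t_0:=a_--2L-C_2$. If $C_2$ is large, then $\sup_{x+K_t}\psi-2\Lambda t>1$ for $t\le t_0$. By \eqref{eq:xy} and \eqref{eq:skoda}, there is an integer $C_3$ such that
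\begin{equation}\label{eq:shallow}
\sup_{x+K_t}\psi\ge1-C_3\bigl(L-\rho(y)\bigr)
\qquad\text{for }t_0-1\le t\le0,\quad y\in x+K_0 .
\end{equation}
Lemma~\ref{lem:strict}, applied to $4C_3\rho$ and $4C_3L$, gives $\psi\in\mathcal K$ with
\begin{equation}\label{eq:psi}
\theta_\psi\ge\delta\Bigl(1+\frac\psi{4C_3(L-\rho)}\Bigr)\omega,\qquad\delta=\frac1{CL^n}.
\end{equation}

Let $q_i^0$ be a potential of $\theta$ on $U_i'$. Define $S_i(\psi,\cdot)$ using $q_i=q_i^0-\frac\delta8|z|^2$, and put
\[
F_i:=\inf_{t\le0}\bigl(S_i(\psi,K_t)-2\Lambda t\bigr).
\]
By the choice of $t_0$, this infimum is unchanged if we discard $t\le t_0$.

We claim that $\sup_{x+K_t}(\psi+q_i)$ is psh in $(x,w)$ on $\{t_0-1<t<0\}$. Convolving $\psi+q_i^0$ gives smooth functions $\psi_s\downarrow\psi$. The coefficients in \eqref{eq:psi} are continuous and $\psi\le0$. So $\psi_s$ satisfies \eqref{eq:psi} up to an error $o(1)(1+|\psi_s|)\omega$. Let $(x,w)$ range over a compact set, and let $y$ maximize $\psi_s+q_i$ on $x+K_t$. By \eqref{eq:skoda}, $\psi_s(y)$ is bounded independently of $s$. By \eqref{eq:shallow}, $\psi_s(y)\ge-C_3(L-\rho(y))$. Thus, for small $s$, we have $\theta_{\psi_s}\ge\frac\delta2\omega$ near $y$, and $\psi_s+q_i$ is psh there. The claim follows from the second part of Lemma~\ref{lem:sup} by a decreasing limit.

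The gauge is continuous off $Z$. So, locally in $x$, there is $w_0$ such that $|w|=w_0$ corresponds to $t_0-1<t<t_0$. Apply the minimum principle on the pseudoconvex domain $\{|w|>w_0,\ t<0\}$, as in \eqref{eq:legendre}. It shows that $F_i+2\Lambda b$ is psh with respect to
\[
\theta-\tfrac\delta8\omega+2\Lambda\bigl(\gamma+(\tau+\eps)\omega\bigr).
\]
By \eqref{eq:charts}, $F_i\le F_j+C\eps$. Gluing and extending across $Z$, we obtain a quasi-psh function $\varphi$ on $X$ with
\[
\theta+2\Lambda\gamma+\ddc\varphi\ge\Bigl(\frac1{C|\log\eps|^n}-C\sqrt\eps\Bigr)\omega .
\]
The form $\theta+2\Lambda\gamma$ is closed, so the left-hand side is a K\"ahler current when $\eps$ is small.
\end{proof}

\section{Currents with sublinear mass growth}

We use two further facts. First, let $\chi$ be a Hermitian form and $h$ a smooth function. The largest $\chi$-psh function $P_\chi(h)$ below $h$ is of class $C^{1,1}$ \cite{CZ19}. Its Monge--Amp\`ere measure is $\mathbf 1_{\{P_\chi(h)=h\}}(\chi_h)^n_+$.

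Second, if $v$ and $v'$ are bounded $A\omega$-psh functions with $|v-v'|\le L$, then
\begin{equation}\label{eq:relative}
\int_X(A\omega+\ddc v')^n\le C_{A,L}\int_X\bigl((A+1)\omega+\ddc v\bigr)^n .
\end{equation}
To see this, let $\Pi$ be a product of $n-1$ factors taken from $A\omega+\ddc v'$, $A\omega+\ddc v$ and $\omega$. Then $\int\Pi\wedge\ddc(v'-v)=\int(v'-v)\,\ddc\Pi$. The measure $\ddc\Pi$ is dominated by products having no more factors $A\omega+\ddc v'$ than $\Pi$ has. Induction on the number of such factors gives \eqref{eq:relative}.

\begin{proof}[Proof of Theorem~\ref{thm:current}]
We may assume $\psi\le0$. Let $M(t)$ be the mass in the statement, and choose $a>0$ with $c_0:=\int_{\{\psi>-a\}}T_{\ac}^n>0$. Put $\Theta=\theta\boxplus\theta$, and let $u$ be a smooth function on $X\times X$. By Theorem~\ref{thm:main}, it suffices to show that
\begin{equation}\label{eq:goal}
\int_{X\times X}(\Theta_u)_+^{2n}\ge\binom{2n}n c_0^2 .
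\end{equation}
Put $K=\sup|u|$ and $L=2K+2a+4$, and fix a large $t$.

By \cite{Dem92}, there are functions $\psi_k\downarrow\psi$ with analytic singularities, smooth off their poles, such that $\theta_{\psi_k}\ge-\eps_k\omega$ with $\eps_k\downarrow0$. Let $f$ be a regularized maximum of $\psi_k$ and $-t$, equal to $\psi_k$ where $\psi_k\ge1-t$. For large $k$, it is smooth and $\omega$-psh, and $-t\le f\le1$. Choose a Hermitian form $\chi=\theta_f+\zeta\omega$, where $0<\zeta\le3$ and $\zeta=2\eps_k$ on $\{f\ge-3t/4\}$. Below, $o(1)$ refers to $k\to\infty$ with $t$ fixed. All potentials involved are then uniformly bounded and uniformly quasi-psh. By CLN, replacing $\chi$ by the closed form $\theta_f$ on $\{f\ge-3t/4\}$ changes the integrals by $o(1)$.

\medskip
\emph{Step 1.} We lower the potential where it is very negative, while keeping most of the mass. Choose a smooth function $h$ with $-L\le h\le0$, equal to $0$ on $\{f\ge-t/4\}$ and to $-L$ on $\{f\le-t/2\}$. Put
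\[
\varphi=P_\chi(h),\qquad\varrho=\max(1+4f/t,0)^3,\qquad R=\sum_{j=0}^{n-1}\chi^j\wedge\chi_\varphi^{n-1-j}.
\]
Then $0\le\varphi+L\le L$ and $\ddc\varrho\ge-C\omega/t$. By \eqref{eq:relative}, $\int\omega\wedge R\le C_LM(t)+o(1)$. Since $h=0$ on the support of $\varrho$, Stokes' theorem gives
\begin{align*}
\int_{\{\varphi<0\}}\varrho\,\chi^n
&=\int_X\varrho\,(\chi^n-\chi_\varphi^n)\\
&=-\int_X(\varphi+L)\,\ddc\varrho\wedge R+o(1)
\le C_L\frac{M(t)}t+o(1).
\end{align*}
On $\{f>-a\}$ we have $\varrho\ge1/2$. By Bedford--Taylor convergence, $\int_{\{f>-a\}}\chi^n\ge c_0-o(1)$. Hence the set $B=\{f>-a,\ \varphi=0\}$ satisfies
\[
\int_B\chi_\varphi^n=\int_B\chi^n\ge c_0-C_L\frac{M(t)}t-o(1).
\]

\medskip
\emph{Step 2.} We compare masses on the product. Put
\[
\Xi=\chi\boxplus\chi,\qquad\Phi=P_\Xi(u-f\boxplus f),\qquad W=\varphi\boxplus\varphi+K+2a+1 .
\]
On $B\times B$ we have $W>u-f\boxplus f\ge\Phi$. Since $\Phi\ge-K-2$, the choice of $L$ shows that $\{W\ge\Phi\}\subset\{f>-t/2\}^2$. Apply Stokes' theorem to $\max(W,\Phi)$ and $\Phi$, which agree on the open set $\{W<\Phi\}$. We obtain
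\[
\binom{2n}n\Bigl(\int_B\chi_\varphi^n\Bigr)^2
\le\int_{\{W>\Phi\}}\Xi_W^{2n}
\le\int_{\{W\ge\Phi\}}\Xi_\Phi^{2n}+o(1)
\le\int_{X\times X}(\Theta_u)_+^{2n}+o(1).
\]
Let $k\to\infty$, and then let $t\to\infty$ along a sequence with $M(t)/t\to0$. This proves \eqref{eq:goal}.
\end{proof}

\begin{thebibliography}{HPS18}
\small
\bibitem[BD12]{BD12} R. Berman and J.-P. Demailly, Regularity of plurisubharmonic upper envelopes in big cohomology classes, in \emph{Perspectives in analysis, geometry, and topology}, Progr. Math. 296 (2012), 39--66.
\bibitem[Ber09]{Ber09} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, \emph{Ann. of Math.} 169 (2009), 531--560.
\bibitem[BK07]{BK07} Z. B\l ocki and S. Ko\l odziej, On regularization of plurisubharmonic functions on manifolds, \emph{Proc. Amer. Math. Soc.} 135 (2007), 2089--2093.
\bibitem[Bou02]{Bou02} S. Boucksom, On the volume of a line bundle, \emph{Internat. J. Math.} 13 (2002), 1043--1063.
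\bibitem[BGL25]{BGL} S. Boucksom, V. Guedj and C. H. Lu, Volumes of Bott--Chern classes, \emph{Peking Math. J.} (2025), arXiv:2406.01090.
\bibitem[Chi16]{Chi16} I. Chiose, The K\"ahler rank of compact complex manifolds, \emph{J. Geom. Anal.} 26 (2016), 603--615.
\bibitem[CZ19]{CZ19} J. Chu and B. Zhou, Optimal regularity of plurisubharmonic envelopes on compact Hermitian manifolds, \emph{Sci. China Math.} 62 (2019), 371--380.
\bibitem[DX24]{DX24} T. Darvas and M. Xia, The volume of pseudoeffective line bundles and partial equilibrium, \emph{Geom. Topol.} 28 (2024), 1957--1993.
\bibitem[Dem85]{Dem85} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, \emph{Ann. Inst. Fourier} 35 (1985), 189--229.
\bibitem[Dem92]{Dem92} J.-P. Demailly, Regularization of closed positive currents and intersection theory, \emph{J. Algebraic Geom.} 1 (1992), 361--409.
\bibitem[Dem10]{Dem10} J.-P. Demailly, Holomorphic Morse inequalities and asymptotic cohomology groups: a tribute to Bernhard Riemann, \emph{Milan J. Math.} 78 (2010), 265--277.
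\bibitem[Dem11]{Dem11} J.-P. Demailly, A converse to the Andreotti--Grauert theorem, \emph{Ann. Fac. Sci. Toulouse Math.} 20 (2011), 123--135.
\bibitem[DP04]{DP04} J.-P. Demailly and M. P\u aun, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, \emph{Ann. of Math.} 159 (2004), 1247--1274.
\bibitem[DT21]{DT21} E. Di Nezza and S. Trapani, Monge--Amp\`ere measures on contact sets, \emph{Math. Res. Lett.} 28 (2021), 1337--1352.
\bibitem[Fuj78]{Fuj78} A. Fujiki, Closedness of the Douady spaces of compact K\"ahler spaces, \emph{Publ. Res. Inst. Math. Sci.} 14 (1978), 1--52.
\bibitem[Gau77]{Gau77} P. Gauduchon, Le th\'eor\`eme de l'excentricit\'e nulle, \emph{C. R. Acad. Sci. Paris} 285 (1977), A387--A390.
\bibitem[GL22]{GL22} V. Guedj and C. H. Lu, Quasi-plurisubharmonic envelopes 2: Bounds on Monge--Amp\`ere volumes, \emph{Algebr. Geom.} 9 (2022), 688--713.
\bibitem[GZ17]{GZ17} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.
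\bibitem[HPS18]{HPS18} C. Hacon, M. Popa and C. Schnell, Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun, \emph{Contemp. Math.} 712 (2018), 143--195.
\bibitem[Kis78]{Kis78} C. O. Kiselman, The partial Legendre transformation for plurisubharmonic functions, \emph{Invent. Math.} 49 (1978), 137--148.
\bibitem[Kis79]{Kis79} C. O. Kiselman, Densit\'e des fonctions plurisousharmoniques, \emph{Bull. Soc. Math. France} 107 (1979), 295--304.
\bibitem[Lam99]{Lam99} A. Lamari, Courants k\"ahl\'eriens et surfaces compactes, \emph{Ann. Inst. Fourier} 49 (1999), 263--285.
\bibitem[Li26]{Li26} M.-L. Li, Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, I, arXiv:2611.11925.
\bibitem[PT18]{PT18} M. P\u aun and S. Takayama, Positivity of twisted relative pluricanonical bundles and their direct images, \emph{J. Algebraic Geom.} 27 (2018), 211--272.
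\bibitem[Pop08]{Pop08} D. Popovici, Regularization of currents with mass control and singular Morse inequalities, \emph{J. Differential Geom.} 80 (2008), 281--326.
\bibitem[Pop16]{Pop16} D. Popovici, Sufficient bigness criterion for differences of two nef classes, \emph{Math. Ann.} 364 (2016), 649--655.
\bibitem[Siu84]{Siu84} Y.-T. Siu, A vanishing theorem for semipositive line bundles over non-K\"ahler manifolds, \emph{J. Differential Geom.} 19 (1984), 431--452.
\bibitem[Tos26]{Tos26} V. Tosatti, Transcendental Morse inequality on K\"ahler manifolds, arXiv:2608.30153.
\bibitem[Var89]{Var89} J. Varouchas, K\"ahler spaces and proper open morphisms, \emph{Math. Ann.} 283 (1989), 13--52.
\bibitem[XZ26]{XZ26} M. Xia and K. Zhang, A counterexample to the bounded mass property, arXiv:2608.21053.
\end{thebibliography}

\end{document}
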